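\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sn}{\slashed{\nabla}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\mach}{\mathfrak{m}}
\newcommand{\src}{\mathfrak{s}}
\newcommand{\dist}{\mathfrak{d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
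\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\En}{\mathbb{E}}
\newcommand{\Tboot}{T_{\textsf{Boot}}}
\newcommand{\step}[1]{\medskip\noindent\underline{\textbf{#1}}.}

\begin{document}

\title[Smooth flows near Bondi and Michel accretion]{Two theorems on $3D$ compressible flow near transonic Bondi and Michel accretion: Stable global solutions without symmetry \& breakdown for small localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $3D$ compressible Euler equations near the two classical steady transonic accretion flows: Bondi's flow of a polytropic gas onto a point mass, for every $1\le\gamma<5/3$, and Michel's flow of a relativistic fluid with $p=K\varrho$ onto a Schwarzschild black hole, for every $0<K<1$.

Our first theorem shows that each of these flows attracts an open set of global smooth solutions. The data are the steady flow, plus an arbitrarily small positive density tail of order $1/r$, plus any perturbation that is small relative to the tail. The perturbation needs no symmetry and may carry compactly supported vorticity. The solution never forms a shock, and it converges uniformly to the steady flow at the rate $1/t$, on both sides of the sonic sphere. Our second theorem shows that a restriction on the data is necessary: there are arbitrarily small compactly supported perturbations whose classical lifespan is finite.

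The sound waves propagate on an acoustic black hole, and their equation violates the null condition and the weak null condition. We prove that the acoustic metric has exactly one sphere of trapped rays, derive a local energy estimate that tolerates time-dependent perturbations of the metric, and propagate a rarefactive sign along the outgoing sound cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove two theorems on the long-time behavior of classical solutions near steady spherical accretion. We treat two models at once. The first is a polytropic gas in the field of a point mass $M>0$:
\begin{equation}\label{E:NEWTON}
\p_t\rho+\operatorname{div}(\rho v)=0,\qquad \p_tv+v\cdot\nabla v+\frac{\nabla p}{\rho}=-\frac{Mx}{r^3},\qquad p=\frac{\rho^\gamma}{\gamma},\quad 1\le\gamma<\frac53,
\end{equation}
where $x\in\R^3$ and $r=|x|$. The second is a relativistic fluid on a fixed Schwarzschild background $g$:
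\begin{equation}\label{E:REL}
\nabla_a\big((\varrho+p)u^au^b+pg^{ab}\big)=0,\qquad g(u,u)=-1,\qquad p=K\varrho,\quad 0<K<1.
\end{equation}
Each model has a smooth, steady, radial inflow that is at rest at infinity, subsonic outside a sphere $\{r=r_s\}$, and supersonic inside it. These are the flows of Bondi \cite{Bondi} and Michel \cite{Michel}. We work on
\[
\Sigma:=\{r\ge r_0\},
\]
where $r_0$ is any fixed radius in $(0,r_s)$ for \eqref{E:NEWTON}, and in $(2M,r_s)$ for \eqref{E:REL}. The fluid leaves $\Sigma$ supersonically, so no boundary condition is imposed.

Stability in the class of smooth solutions raises two questions:
\begin{quote}
\begin{itemize}
\item Is the steady flow the final state of an \emph{open set} of smooth, time-dependent, three-dimensional flows?
\item Does \emph{every} sufficiently small smooth perturbation remain smooth?
\end{itemize}
\end{quote}
We show that the answer to the first question is yes, and that the answer to the second is no.

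\subsection{Motivation and context}

Bondi's solution is the standard model for the rate at which a compact object captures gas, and its stability has been discussed since \cite{Bondi}. Most of the mathematical results are linear. Linear perturbations were studied by Garlick \cite{Garlick} and Moncrief \cite{Moncrief}. Moncrief showed that potential perturbations solve the wave equation of an \emph{acoustic metric} with a horizon at $r=r_s$, and that their energy outside this horizon stays bounded. He also observed that vorticity of bounded extent is swallowed in finite time. Kovalenko--Eremin \cite{KE} found that non-radial perturbations can be amplified as they approach $r=0$, which is one reason to keep $r_0$ fixed. Numerical work includes the computation of quasi-normal modes by Chaverra--Morales--Sarbach \cite{CMS} and the nonlinear simulations of Mach--Malec \cite{MM}.

The rigorous nonlinear results that we know of have one space variable. LeFloch--Xiang \cite{LX} constructed spherically symmetric weak solutions to \eqref{E:REL}. Ohnawa--Suzuki \cite{OS} recently proved the asymptotic stability of smooth transonic flows in a quasi-one-dimensional nozzle of finite length.

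On the unbounded domain $\Sigma$, a further difficulty appears far from the accretor. Outgoing sound waves decay only like $1/t$, which leaves them enough time to steepen. Near a constant state, this produces singularities from small data \cite{John,Sideris,Chr}. Global solutions exist when the outgoing wave is rarefactive. Yu \cite{Yu} constructed such solutions from data at infinity, and Wang \cite{Wang} constructed them in an exterior region. Abbrescia--Speck--Yu \cite{ASY} proved global existence for an open set of small spherically symmetric data near a constant state. The device of a positive $1/r$ density tail, whose radiation field has one sign at every retarded time, is theirs, and we use it below. Their estimates rely on Riemann invariants and hence on symmetry.

Quasilinear wave equations on black hole backgrounds have been treated by Lindblad--Tohaneanu \cite{LT} and by Dafermos--Holzegel--Rodnianski--Taylor \cite{DHRT}, among others. Those results require a null or weak null structure at infinity, which \eqref{E:NEWTON} and \eqref{E:REL} do not have.

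\subsection{Informal description of the main theorems}

The precise statements are Theorems~\ref{T:GLOBAL} and \ref{T:BREAKDOWN}.

\begin{theorem}[Informal version of the global stability theorem]\label{T:ROUGH1}
Add to the Bondi or Michel flow an explicit positive density tail of size $\eps/r$, where $\eps>0$ is sufficiently small. Then add any smooth perturbation whose vorticity is supported in a given ball and whose weighted Sobolev norm is at most a small fixed multiple of $\eps$. The solution is smooth on $[0,\infty)\times\Sigma$. Its difference from the steady flow is $O(\eps t^{-1})$ in $C^1(\Sigma)$ and $O(\eps t^{-6/5})$ on compact sets.
\end{theorem}

\begin{theorem}[Informal version of the breakdown theorem]\label{T:ROUGH2}
Each of the steady flows has arbitrarily small, smooth, compactly supported perturbations whose classical lifespan is finite.
\end{theorem}

To our knowledge, Theorem~\ref{T:ROUGH1} is the first nonlinear convergence theorem for either flow without symmetry. It covers all $\gamma\ge1$ for which Bondi's flow has a sonic sphere. Theorem~\ref{T:ROUGH2} is much easier, and its proof adapts a classical argument. We do not study solutions after a shock has formed, variable entropy, or self-gravity.

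\subsection{Overview of the analysis}

The vorticity leaves $\Sigma$ in finite time. Afterwards, the perturbation is the differential of a potential $\phi$ that solves a quasilinear wave equation. We write $\phi=\eps\Theta+\psi$, where $\Theta$ is an explicit approximate solution that carries the tail and $\psi$ has finite energy.

\subsubsection{The acoustic black hole}
The acoustic metric is known only implicitly. In Lemma~\ref{L:TRAP}, we prove that it has exactly one sphere of trapped rays, and that this sphere is non-degenerate. The red-shift multiplier of Dafermos--Rodnianski \cite{DR1,DR2} and a Morawetz multiplier of the kind used on Schwarzschild \cite{DR1,MMTT} then control the solution up to an undifferentiated term of unknown sign. We remove that term by a compactness argument at fixed frequency. This argument uses the equation only in $H^{-1}$, so the final estimate survives a perturbation of the metric without losing a derivative.

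\subsubsection{Decay away from the sound cone}
We commute with translations, rotations, and scaling, and we let the energies grow like a small power of $t$. The inequalities of Klainerman--Sideris \cite{KS} and a stationary estimate then give decay faster than $1/t$ outside a thin neighborhood $\cW$ of the cone $\{r=t\}$. Counting the scaling field as several derivatives, and using it together with a stationary estimate to gain interior decay, are techniques from Metcalfe--Tataru--Tohaneanu \cite{MTT}.

\subsubsection{Rarefaction near the sound cone}
In $\cW$, the function $w=r\p_t\phi$ solves a Burgers equation up to integrable errors. This is H\"ormander's asymptotic equation \cite{Hor}. The tail makes $\p_tw$ negative on the boundary of $\cW$, and a barrier keeps it negative inside. The sharp $1/t$ bounds then follow by integration along characteristics, as in Lindblad's scheme \cite{Lindblad}.

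\subsection{A common form of the two Euler systems}

For \eqref{E:NEWTON}, we set $c^2:=\rho^{\gamma-1}$ and
\[
\beta:=\Big(\frac12|v|^2+\int_1^\rho y^{\gamma-2}\,dy-\frac Mr\Big)dt-v_i\,dx^i .
\]
For \eqref{E:REL}, we rescale time so that sound has unit speed at infinity. Thus
\[
g=-K^{-1}(1-z)\,dt^2+(1-z)^{-1}dr^2+r^2d\omega^2,\qquad z:=\frac{2M}r,\qquad n:=\frac1K-1,
\]
and $\det g$ is constant in the coordinates $(t,x)=(t,r\omega)$. We set $\mathsf h:=\varrho^{K/(1+K)}$ and $\beta_a:=-\mathsf hu_a$, so that $p=K(-g^{ab}\beta_a\beta_b)^{1+n/2}$.

In both cases, the four components of $\beta$ determine the state of the fluid, and $p=p(x,\beta)$. The current $J^a:=\p p/\p\beta_a$ equals $(\rho,\rho v)$ in the first case and $(1+K)\mathsf h^{1/K}u^a$ in the second. For $C^1$ solutions with positive density, the Euler equations are equivalent to
\begin{equation}\label{E:EULER}
\p_aJ^a=0,\qquad J^a(\p_a\beta_b-\p_b\beta_a)=0 .
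\end{equation}
The vorticity is $d\beta$. The inverse acoustic metric, with a convenient conformal factor, is $G^{ab}:=-\p^2p/\p\beta_a\p\beta_b$. In the two cases,
\begin{equation}\label{E:G}
G^{ab}\xi_a\xi_b=\rho\big(|\vec\xi|^2-c^{-2}(\xi_0+v\cdot\vec\xi)^2\big),\qquad G^{ab}=(1+K)\mathsf h^n(g^{ab}-nu^au^b).
\end{equation}
Both systems are symmetrizable hyperbolic. We use without further comment their standard local theory \cite{Majda,Hor}: existence, uniqueness, finite speed of propagation, and continuation under $C^1$ bounds. It applies on $\Sigma$ because all characteristics exit through $\{r=r_0\}$.

\section{The steady flows and their acoustic geometry}

In this section, we recall the steady flows and derive the properties of their acoustic metrics that we need.

\subsection{The steady flows}\label{SS:STEADY}

Let $\mach:=|v|^2/c^2$ for \eqref{E:NEWTON} and $\mach:=n(u^r)^2/(1-z)$ for \eqref{E:REL}. A radial flow is subsonic exactly where $\mach<1$. We write $\mach=e^{-s}$.

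For \eqref{E:NEWTON}, we normalize $\rho=1$ at infinity and set
\[
r_s:=\frac{(5-3\gamma)M}4,\qquad \xi:=\log\frac r{r_s},\qquad \theta:=\frac{\gamma-1}{\gamma+1}\in\Big[0,\frac14\Big).
\]
The steady equations say that $\beta_0=0$ and that $\rho^{\gamma+1}\mach r^4$ is constant. If $\mach(r_s)=1$, they give $c^2=\frac2{5-3\gamma}e^{\theta(s-4\xi)}$.

For \eqref{E:REL}, we normalize $\beta_0=1$ by scaling $\varrho$, and we define $\xi$ by $z=4/(4+ne^\xi)$. The value $\xi=0$ corresponds to $r_s:=2M(1+n/4)$. The steady equations say that $\mathsf h^2(1-z)(1+\mach/n)$ and $\mathsf h^{2n+2}(1-z)\mach r^4$ are constant.

In both cases, we require $s=0$ at $\xi=0$ and eliminate the density. The result is
\begin{equation}\label{E:FH}
F(s)=H(\xi),\qquad F(s):=\int_0^s(1-e^{-y})\varphi_1(y)\,dy,\qquad H(\xi):=\int_0^\xi(1-e^{-y})\varphi_2(y)\,dy,
\end{equation}
where
\begin{align*}
\varphi_1(y)&=(1-\theta)e^{\theta y},&\varphi_2(y)&=4(1-4\theta)e^{4\theta y}&&\text{for \eqref{E:NEWTON}},\\
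\varphi_1(y)&=\frac n{n+e^{-y}},&\varphi_2(y)&=\frac{4n}{n+4e^{-y}}&&\text{for \eqref{E:REL}}.
\end{align*}
The only critical point of $F$, and of $H$, is a non-degenerate minimum at $0$. Both functions tend to $+\infty$ at $\pm\infty$. Taking signed square roots in \eqref{E:FH}, we obtain an increasing diffeomorphism $s=s(\xi)$ of $\R$. With the velocity directed inward, it defines the \emph{Bondi} or \emph{Michel flow} $\bar\beta$. The form $\bar\beta$ is closed. By the implicit function theorem, the density and $r^2$ times the radial velocity are smooth functions of $1/r$ up to $1/r=0$.

\subsection{The linearized operator}

Let $\bar G$ be $G$ evaluated at $\bar\beta$. In the relativistic case, we divide $p$ by a constant so that $\bar G\to\operatorname{diag}(-1,1,1,1)$ at infinity, as it does in the Newtonian case. We set $P:=\p_a\bar G^{ab}\p_b$ and $\Box:=-\p_t^2+\Delta$. Let $\sn$ and $\slashed\Delta$ be the gradient and Laplacian of the unit sphere. Then
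\begin{equation}\label{E:P}
r^2P\psi=-\sa\psi_{tt}+\sfb\psi_{rt}+(\sfb\psi_t)_r+(D\psi_r)_r+\se\slashed\Delta\psi .
\end{equation}
By \eqref{E:G}, the coefficients depend only on $r$ and have the following properties.
\begin{itemize}
\item $\sa$, $\sfb$, $\se$, and $\sa D+\sfb^2$ are positive. We set $A:=(\sa D+\sfb^2)^{1/2}$.
\item $D$ is a positive multiple of $1-\mach$. Hence it has the sign of $r-r_s$, and $D'(r_s)>0$.
\item $\sa/r^2$, $D/r^2$, $\se$, and $\sfb$ are smooth functions of $1/r$. The first three equal $1$ at infinity.
\end{itemize}
In particular, $P-\Box=O(r^{-1})\p^2+O(r^{-2})\p$. Here and below, each derivative of a time-independent coefficient gains a factor of $1/r$. We define
\[
X:=\frac{D\p_r+\sfb\p_t}A,\qquad V:=\frac{D\se}{A^2}.
\]
The quadratic form $\cG:=r^2\bar G$ satisfies
\begin{equation}\label{E:FORM}
D\,\cG(d\psi,d\psi)=A^2\big\{(X\psi)^2-\psi_t^2+V|\sn\psi|^2\big\}.
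\end{equation}
From \eqref{E:G}, we find that $V=c^2(1-\mach)/r^2$ for \eqref{E:NEWTON} and $V=(1-z)(1-\mach)/r^2$ for \eqref{E:REL}. The critical points of $V$ are the radii of circular sound rays.

\begin{lemma}[A single non-degenerate trapped sphere]\label{L:TRAP}
The function $V$ has exactly one critical point $r_p$ in $[r_s,\infty)$. Moreover, $r_p>r_s$ and $V''(r_p)<0$.
\end{lemma}

\begin{proof}
We have $V>0$ on $(r_s,\infty)$, $V(r_s)=V(\infty)=0$, and $V'(r_s)>0$. It therefore suffices to show that $(\log V)''<0$ at every critical point. In this proof, $V$ and $s$ are functions of $\xi>0$. We put $\sk:=1/(e^s-1)$, so that $\sk'=-\sk(1+\sk)s'$.

\step{An inequality common to both models}
The function $e^{-y}\varphi_1$ is non-increasing and $\varphi_2$ is non-decreasing. Since $\sinh y\ge y$ for $y\ge0$, it follows that
\[
F\ge F'\,\frac{e^s-1-s}{e^s-1}\ge\frac{1-e^{-s}}2F',\qquad H\le H'\,\frac{\xi-1+e^{-\xi}}{1-e^{-\xi}}\le\frac{e^\xi-1}2H'.
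\]
Because $F=H$ and $s'=H'/F'$, this gives $1/(e^\xi-1)\le(1+\sk)s'$. Let $\ell_1:=(\log\varphi_1)'(s)$ and $\ell_2:=(\log\varphi_2)'(\xi)$. Then
\begin{equation}\label{E:SPP}
\frac{s''}{s'}=\frac1{e^\xi-1}+\ell_2-(\sk+\ell_1)s'\le(1-\ell_1)s'+\ell_2 .
\end{equation}

\step{The Michel flow}
Here $\ell_1>0$, $\ell_2=z$, $z'=-z(1-z)$, and $(\log V)'=\sk s'-2+3z$. At a critical point, $\sk s'=2-3z$, and \eqref{E:SPP} yields
\[
(\log V)''\le-(\sk s')^2+\sk s'z-3z(1-z)=-(\sk s')^2-z<0 .
\]

\step{The Bondi flow}
We first show that $s'<4$. We have
\[
F'=\theta F+1-e^{-(1-\theta)s},\qquad H'=4\big(\theta H+1-e^{-(1-4\theta)\xi}\big).
\]
Hence $4-s'$ has the sign of $\Lambda:=(1-\theta)s-(1-4\theta)\xi$. Since $s'(0)^2=4(1-4\theta)/(1-\theta)$, we have $\Lambda'(0)>0$. At a first positive zero of $\Lambda$, we would have $s'=4$ and $\Lambda'=3>0$, which is impossible. Thus $s'<4$.

Next, $(\log V)'=(\sk+\theta)s'-2-4\theta$. At a critical point, it follows that $\sk>1/2$ and $4\theta/s'\le(\sk+\theta)/3$. Using \eqref{E:SPP} with $\ell_1=\theta$ and $\ell_2=4\theta$, we conclude that
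\begin{align*}
\frac{(\log V)''}{(s')^2}&\le-\sk(1+\sk)+(\sk+\theta)(1-\theta)+\frac{(\sk+\theta)^2}3\\
&=-\frac23\sk^2-\frac13\theta\sk+\theta-\frac23\theta^2\le-\frac16(1-\theta)(1-4\theta)<0 .\qedhere
\end{align*}
\end{proof}

\subsection{The equation for potential perturbations}

\begin{lemma}[The quasilinear wave equation]\label{L:QUASI}
For small $\p\phi$, the form $\beta=\bar\beta+d\phi$ solves \eqref{E:EULER} if and only if
\begin{equation}\label{E:QUASI}
P\phi+h^{ab}(x,\p\phi)\p_a\p_b\phi=r^{-2}Q(x,\p\phi).
\end{equation}
Here $h=G-\bar G$ and $Q$ are smooth functions of $(1/r,\omega,\p\phi)$, with $h=O(|\p\phi|)$ and $Q=O(|\p\phi|^2)$. Let $\hat\omega:=(1,-\omega)$. There is a constant $\kappa>0$ such that
\begin{equation}\label{E:KAPPA}
h^{ab}(x,y\hat\omega)\hat\omega_a\hat\omega_b=2\kappa y+O(|y|/r+y^2).
\end{equation}
\end{lemma}

\begin{proof}
The second equation in \eqref{E:EULER} holds because $\beta$ is closed. Expanding the first gives \eqref{E:QUASI}. The right side comes from differentiating the nonlinear part of $J$ in its explicit $x$-dependence. At $1/r=0$, that part does not depend on $\omega$, which accounts for the factor $r^{-2}$.

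At $1/r=0$, the number $-2\kappa$ is the third derivative of $y\mapsto p(\bar\beta+y\hat\omega)$ at $y=0$. For \eqref{E:NEWTON}, this function is $\gamma^{-1}+y-\frac{\gamma+1}6y^3+O(y^4)$, so $\kappa=(\gamma+1)/2$. For \eqref{E:REL}, it is $(1+2y-ny^2)^{1+n/2}/((n+1)(n+2))$, so $\kappa=n$.
\end{proof}

\section{Data, vectorfields, and conventions for constants}

\subsection{Conventions}

We fix $\nu:=10^{-3}$ and $\eta:=\nu/41$. The data will involve a large width $R$ and a small amplitude $\eps$. The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend on the steady flow and on $r_0$, but \emph{not} on $R$, $\eps$, or time. Constants that may depend on $R$ are written $C_R$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\Sigma,dx)$, and $\p$ denotes the Cartesian spacetime gradient. We set
\[
\jb y:=1+|y|,\qquad q:=t-r,\qquad\tau:=1+t+r,\qquad\dist:=\min\{r,\jb q\},\qquad\src:=\frac1{r\tau\jb q}.
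\]
Direct integration gives
\begin{equation}\label{E:SRC}
\|r\src\|\lesssim1,\qquad\|r^{-\lambda}\src\|\lesssim\jb t^{-1-\lambda}\quad(\lambda=0,\tfrac14).
\end{equation}

\subsection{Vectorfields and norms}

Let $\Gamma$ denote any of $\p_t$, $\p_r$, and the rotations $\Omega$, and let $S:=t\p_t+r\p_r$. For $I=(\alpha,m)$, we define
\[
Z^I:=\Gamma^\alpha S^m,\qquad\hat Z^I:=\Gamma^\alpha(S+2)^m,\qquad|I|:=|\alpha|+4m .
\]
Thus $S$ counts as four derivatives. We also define
\[
[\psi]_k:=\sum_{|I|\le k}|\p Z^I\psi|,\qquad\En_k[\psi](t):=\|[\psi]_k(t)\|,\qquad\|\chi\|_{\mathcal H}:=\sum_{|\alpha|\le40}\|r^{|\alpha|}\nabla^\alpha\chi\| ,
\]
with $[\psi]_k:=0$ for $k<0$. Commuting the vectorfields with each other or with $\p$ produces only lower-order terms with bounded coefficients, and we do so freely. Since $\Box S=(S+2)\Box$, we have
\begin{equation}\label{E:SCOMM}
PS^m=(S+2)^mP+\sum_{i<m}\big\{O(r^{-1})\p^2+O(r^{-2})\p\big\}S^i ,
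\end{equation}
with time-independent coefficients.

We say that a smooth function $\psi$ is \emph{regular to order $k$} if $\En_k[\psi]$ and $\|r^{-1}Z^I\psi\|$, $|I|\le k$, are locally bounded in time. This justifies the integrations by parts at spatial infinity below. For functions with $u/r\in L^2$, we have the standard Hardy and Sobolev inequalities
\begin{gather}
\|r^{-1-\lambda}u\|\lesssim\|r^{-\lambda}\p_ru\|\quad(\lambda=0,\tfrac14),\qquad r^{1/2}|u|\lesssim\sum_{|\alpha|\le2}\|\p_r\Omega^\alpha u\|,\label{E:HARDY}\\
|x|\,|u(x)|\lesssim\sum_{|\alpha|\le3}\|\Gamma^\alpha u\|_{L^2(|x|\le r\le|x|+1)}.\label{E:SOB}
\end{gather}

\subsection{The tail}\label{SS:TAIL}

Let $R\ge1$ and $0\le t_0\le R$. We define
\[
\Psi(y):=\int_0^{y+t_0}(R^2+\tilde y^2)^{-5/8}\,d\tilde y,\qquad\Theta_0(t,r):=\frac1r\int_{t-r}^{t+r}\Psi(y)\,dy=\frac1{2\pi}\int_{\mathbb S^2}\Psi(t+x\cdot\omega')\,d\omega' .
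\]
Then $\Box\Theta_0=0$. However, $P\Theta_0$ contains the first-order term $r^{-2}\sfb'\p_t\Theta_0$, which is too large for our argument. We cancel it by setting
\begin{equation}\label{E:THETA}
\zeta(r):=\int_r^\infty\frac{\sfb(y)-\sfb(r_s)}{D(y)}\,dy,\qquad\Theta=\Theta_{R,t_0}:=\Theta_0+\zeta\p_t\Theta_0 .
\end{equation}
The function $\zeta$ is smooth across $r_s$, it is $O(1/r)$, and $P\zeta=-r^{-2}\sfb'$. Note that $\Theta_{R,t_0}(t,\cdot)=\Theta_{R,0}(t+t_0,\cdot)$. The tail in our main theorem is
\begin{equation}\label{E:TAILDATA}
\mathfrak T_R:=d\Theta_{R,0}|_{t=0}=\Upsilon_R\,dt+d(\zeta\Upsilon_R),\qquad\Upsilon_R(r):=\frac2r\int_0^r(R^2+y^2)^{-5/8}\,dy .
\end{equation}
For large $r$, it raises the density by a positive multiple of $1/r$ and changes the velocity by $O(r^{-3})$.

\begin{lemma}[Estimates for the tail]\label{L:TAIL}
For $t\ge0$ and all $I$ and $\alpha$, the following estimates hold uniformly in $R$ and $t_0$:
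\begin{gather}
|Z^I\p\Theta|\lesssim\tau^{-1},\qquad|Z^I\p^2\Theta|\lesssim r^{-1}\jb q^{-1},\qquad|Z^IP\Theta|\lesssim\src,\label{E:TAIL1}\\
|\p\Theta|\lesssim r^{1/4}\jb t^{-5/4},\qquad|Z^I\Theta|\lesssim r^{-1/4}\quad(|I|\ge1),\label{E:TAIL2}\\
\|\Gamma^\alpha\p_t^jP\Theta\|\lesssim R^{-7/4}\jb t^{-j}\quad(j=0,1),\qquad\|P\Theta\|_{\mathcal H}\lesssim R^{-7/4}\quad(t\le R).\label{E:TAIL3}
\end{gather}
\end{lemma}

\begin{proof}
The function $S^m\Theta_0$ is given by the same formulas as $\Theta_0$, with $\Psi_m:=(y\p_y)^m\Psi$ in place of $\Psi$. We have $|\Psi|\lesssim R^{-1/4}$, and $|\Psi_m^{(j)}(y)|\lesssim(R+|y|)^{-1/4-j}$ when $m+j\ge1$. We claim that for $j\ge1$,
\begin{equation}\label{E:FLAT}
|\p^jS^m\Theta_0|\lesssim R^{-1/4}(R+t+r)^{-1}(R+|q|)^{1-j}.
\end{equation}
For $r\le(R+t)/2$, differentiating the spherical mean gives the stronger bound $(R+t)^{-1/4-j}$. For $r\ge(R+t)/2$, we differentiate the first formula for $\Theta_0$ and use $R+|q|\lesssim r$.

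This proves the first two bounds in \eqref{E:TAIL1} and the first bound in \eqref{E:TAIL2}. For the second bound in \eqref{E:TAIL2}, it remains to note that $|S^m\Theta_0|\lesssim r^{-1}\int_{t-r}^{t+r}\jb y^{-1/4}dy\lesssim r^{-1/4}$ when $m\ge1$.

Finally, $r^{-1}\p_r\Theta_0=\frac12(\delta^{ij}-\omega^i\omega^j)\p_i\p_j\Theta_0$. Hence \eqref{E:P} and the choice of $\zeta$ give
\[
P\Theta=O(r^{-1})\p^2\Theta_0+O(r^{-2})\p^3\Theta_0 .
\]
Inserting \eqref{E:FLAT} yields the last bound in \eqref{E:TAIL1}, and integrating yields \eqref{E:TAIL3}. For the $\mathcal H$ norm, we use that $R+|q|\gtrsim R+r$ when $t\le R$.
\end{proof}

\section{Linear estimates on the acoustic black hole}

In this section, $T\ge2$, and $h^{ab}(t,x)$ is any smooth symmetric matrix on $[0,T]\times\Sigma$ with
\begin{equation}\label{E:H}
|h|+|\p h|\le\delta\jb t^{-1}.
\end{equation}
We set $P_h:=P+h^{ab}\p_a\p_b$. With all time norms taken over $[0,T]$, we define
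\begin{align*}
\|\psi\|_\cX^2&:=\sup_t\|\p\psi\|^2+\int_0^T\!\!\int_\Sigma r^{-1-\eta}\Big\{\Big(1-\frac{r_p}r\Big)^2|\p\psi|^2+\frac{\psi^2}{r^2}\Big\}\,dx\,dt,\\
\|F\|_\cY&:=\inf_{F=F_1+F_2}\Big\{\|F_1\|_{L^1L^2}+\|F_1\|_{L^\infty L^2}+\sum_{j=0}^1\|r^{(1+\eta)/2}\p_t^jF_2\|_{L^2L^2}\Big\},\\
\mathcal I[\psi]^2&:=\|\p\psi(0)\|^2+\delta\int_0^T\jb t^{-1}\|\p\psi\|^2\,dt .
\end{align*}
The $\cY$ norm controls the $L^2L^2$ and $L^\infty L^2$ norms.

Unless a measure is displayed, we integrate with respect to $dt\,dr\,d\omega$ or its restrictions. Let $Y=Y^t(r)\p_t+Y^r(r)\p_r$ and $\sw=\sw(r)$. The current
\[
\mathcal J^a:=\cG^{ab}\p_b\psi\,(Y\psi+\sw\psi)-\tfrac12Y^a\cG(d\psi,d\psi)-\tfrac12\cG^{ar}\sw'\psi^2
\]
satisfies
\begin{equation}\label{E:DIV}
\begin{split}
\operatorname{div}\mathcal J={}&r^2P\psi\,(Y\psi+\sw\psi)+AX\psi\,Y'\psi-\tfrac12(Y^r\cG)'(d\psi,d\psi)\\
&+\sw\,\cG(d\psi,d\psi)-\tfrac12(D\sw')'\psi^2,
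\end{split}
\end{equation}
where primes differentiate coefficients with respect to $r$.

\subsection{The red-shift estimate}

For small $\sigma>0$, we put $r_1:=r_s-\sigma$ and
\[
\mathcal F[\psi]:=\int_{r=r_1}\big(\psi^2+\psi_t^2+|\sn\psi|^2+\sigma\psi_r^2\big).
\]

\begin{lemma}[Red-shift]\label{L:RED}
There is an $r_2\in(r_s,r_p)$ with the following property. Let $0\le j\le40$, let $\sigma$ be small, let $\delta\le\sigma^2$, and let $\psi$ vanish for $r\ge r_2$. Then, with a constant independent of $\sigma$,
\[
\|\psi\|_\cX^2+\mathcal F[\psi]\lesssim\|\p\psi(0)\|^2+\big\|P_h\psi+j(r^{-2}D)'\psi_r\big\|_{L^2L^2}^2 .
\]
\end{lemma}

\begin{proof}
We follow \cite{DR2}. In \eqref{E:DIV}, take $\sw=0$ and $Y=e^{\Lambda r}(\sa\p_t-\sfb\p_r)$. Then
\begin{align*}
-2e^{-\Lambda r}\mathcal J^t&=(\sa\psi_t-\sfb\psi_r)^2+A^2\psi_r^2+\sa\se|\sn\psi|^2,\\
2e^{-\Lambda r}\mathcal J^r&=\sa\sfb\psi_t^2+2\sa D\psi_t\psi_r-\sfb D\psi_r^2+\sfb\se|\sn\psi|^2=:2\mathcal T .
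\end{align*}
On $[r_0,r_s]$, we have $\sa|D|<\sfb^2$, so $\mathcal T$ is comparable to $\psi_t^2+|D|\psi_r^2+|\sn\psi|^2$.

We rewrite \eqref{E:DIV} in terms of $P+j(r^{-2}D)'\p_r$. The remaining quadratic form is $e^{\Lambda r}(\Lambda\mathcal T+\mathcal K_j)$, where $\mathcal K_j$ does not depend on $\Lambda$. On $[r_0,r_s]$, the form $\mathcal T$ degenerates only when $r=r_s$ and $\psi_t=\sn\psi=0$. There, $\mathcal K_j=(j+\frac12)\sfb D'\psi_r^2$ is positive. By compactness, $\Lambda\mathcal T+\mathcal K_j$ is positive definite on $[r_0,r_s]$ for large $\Lambda$, and hence on some $[r_0,r_2]$.

We now integrate over $\{r\ge r_0\}$ and over $\{r\ge r_1\}$. After one integration by parts, the term with $h$ contributes $O(\delta)|\p\psi|^2$ to each bulk and boundary integrand. These errors can be absorbed because $\delta\le\sigma^2$. The Poincar\'e and trace inequalities control the undifferentiated terms.
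\end{proof}

We fix $r_3\in(r_s,r_2)$ and a smooth cutoff $\chi_*(r)$ that equals $1$ for $r\le r_3$ and $0$ for $r\ge r_2$.

\subsection{The Morawetz current}

Fix a smooth function $f(r)$ with $|f|\le1$, $f'>0$, $f(r_p)=0$, and $f=1-r^{-\eta}$ for large $r$. For a small constant $c_1>0$, take
\begin{equation}\label{E:MULT}
Y=fX,\qquad\sw=\frac D{2A^2}(Af)'-c_1\frac DAf^2f' .
\end{equation}
By \eqref{E:FORM}, the identity \eqref{E:DIV} becomes $\operatorname{div}\mathcal J=r^2P\psi\,(Y\psi+\sw\psi)+\cB[\psi]$, where
\[
\cB[\psi]=Af'(1-c_1f^2)(X\psi)^2+c_1Af^2f'\psi_t^2-A\big(\tfrac12fV'+c_1f^2f'V\big)|\sn\psi|^2+U\psi^2
\]
and $U:=-\frac12(D\sw')'$. Lemma~\ref{L:TRAP} gives $-fV'\gtrsim f^2r^{-3}$ on $[r_s,\infty)$ and slightly to the left of $r_s$. For large $r$,
\[
\sw=r^{-1}-\big(1-\tfrac\eta2+c_1\eta\big)r^{-1-\eta}+O(r^{-1-2\eta}).
\]
Hence $U$ is comparable to $r^{-1-\eta}$ on some interval $[r_4,\infty)$, where we take $r_4>r_p$. Moreover, $D\sw'$ vanishes at $r_s$ and tends to $-1$ at infinity, so
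\begin{equation}\label{E:HALF}
\int_{r_s}^\infty U\,dr=\frac12 .
\end{equation}
We fix $c_1$ so small that, on $\{r\ge r_s\}$,
\begin{equation}\label{E:BPLUS}
\cB^+[\psi]:=r^{1-\eta}\big\{(X\psi)^2+f^2\psi_t^2\big\}+\frac{f^2}r|\sn\psi|^2+\frac{\psi^2}{r^{1+\eta}}\le C\big(\cB[\psi]+C\mathbf 1_{r\le r_4}\psi^2\big).
\end{equation}

The next lemma controls the last term in \eqref{E:BPLUS}. Consider a mode $y(r)e^{i\mu t}Y_\ell(\omega)$, where $\mu\in\R$ and $Y_\ell$ is a normalized spherical harmonic of degree $\ell$. Let $\cB_{\mu,\ell}[y]$ be the integral over $\{r\ge r_s\}$ of the Hermitian version of $\cB$. The operator $r^2P$ acts on the mode by
\[
P_{\mu,\ell}\,y=(Dy'+2i\mu\sfb y)'+\big(\sa\mu^2-i\mu\sfb'-\ell(\ell+1)\se\big)y .
\]

\begin{lemma}[Control of the undifferentiated term]\label{L:FREQ}
For every $\vartheta>0$, there is a $\Lambda>r_4$ such that the following holds for all $\mu$, all $\ell$, and all $y\in H^1_{\mathrm{loc}}([r_s,\infty))$:
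\begin{equation}\label{E:FREQ}
\begin{split}
\|y\|_{L^2(r_s,r_4)}^2\le{}&2r_4\,\cB_{\mu,\ell}[y]+\vartheta\|y'\|_{L^2(r_s,r_2)}^2\\
&+\Lambda\,\mathbf 1_{|\mu|+\ell\le\Lambda}\Big\{\|P_{\mu,\ell}\,y\|_{H^{-1}(r_s,\Lambda)}^2+\mu^2|y(r_s)|^2\Big\}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then there are $\Lambda_j\to\infty$ and $(\mu_j,\ell_j,y_j)$ for which the left side equals $1$ and the right side is less than $1$. By \eqref{E:BPLUS}, the integrals of $\cB^+$ and the norms $\|y_j'\|_{L^2(r_s,r_2)}$ are bounded.

On a mode, $X$ acts by $X_\mu y=(Dy'+i\mu\sfb y)/A$, and $\big||y|'\big|\le(A/D)|X_\mu y|$ for $r>r_s$. Thus $|y_j|$ is bounded in $H^1(r_s,r_4)$ and hence in $L^\infty(r_s,r_4)$. It cannot concentrate at $r_p$, so $\|fy_j\|_{L^2(r_s,r_4)}\gtrsim1$. The bound on $\cB^+$ now shows that $\mu_j$ and $\ell_j$ are bounded.

Along a subsequence, $\ell_j=\ell$, $\mu_j\to\mu$, and $y_j\to y$ weakly in $H^1_{\mathrm{loc}}([r_s,\infty))$ and locally uniformly. Using lower semicontinuity, we obtain
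\[
\|y\|_{L^2(r_s,r_4)}=1,\qquad2r_4\,\cB_{\mu,\ell}[y]\le1,\qquad P_{\mu,\ell}\,y=0,\qquad\mu y(r_s)=0 .
\]
The equation shows that $Dy'$ has a limit at $r_s$. This limit is $0$, because $y'$ is square integrable near $r_s$. Therefore $|Dy'+2i\mu\sfb y|\lesssim\int_{r_s}^r|y|$ on bounded intervals, and so $\big||y|'\big|\lesssim\sup_{[r_s,r]}|y|$. If $y(r_s)=0$, Gr\"onwall's inequality gives $y=0$, which is false. Hence $y(r_s)\ne0$ and $\mu=0$.

We may assume that $y(r_s)>0$. The same uniqueness argument shows that $y$ is real. Since $Dy'=\ell(\ell+1)\int_{r_s}^r\se y$, the function $y$ is non-decreasing. If $\ell\ge1$, then $\int^\infty r^{-1}y^2\,dr=\infty$, and \eqref{E:BPLUS} gives $\cB_{0,\ell}[y]=\infty$. If $\ell=0$, then $y^2=1/(r_4-r_s)$, and \eqref{E:HALF} gives $2r_4\,\cB_{0,0}[y]=r_4/(r_4-r_s)>1$. Both cases are contradictions.
\end{proof}

\subsection{Local energy decay for perturbed metrics}

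\begin{proposition}[The basic linear estimate]\label{P:BASIC}
If $\delta$ is sufficiently small and $\psi$ is regular to order $0$, then, uniformly in $T\ge2$,
\[
\|\psi\|_\cX\lesssim\mathcal I[\psi]+\|P_h\psi\|_\cY .
\]
\end{proposition}

\begin{proof}
We will choose $\vartheta$, then $\sigma$, and finally $\delta\le\sigma^2$. No constant below depends on $\sigma$. Put $F:=P_h\psi$ and
\[
\cN:=\|\psi\|_\cX^2+\mathcal F[\psi],\qquad\cD:=\mathcal I[\psi]^2+\|F\|_\cY^2+\|F\|_\cY\|\psi\|_\cX+\sigma\cN,\qquad\cD':=\cD+\sqrt{\cD\cN}.
\]

\step{Step 1: The source terms}
Let $\mathcal M$ be either $\p_t$ or $fX+\sw$. We claim that for $t\le T$,
\begin{equation}\label{E:SOURCE}
\Big|\int_{[0,t]\times\{r\ge r_1\}}r^2P\psi\,\mathcal M\psi\Big|\lesssim\cD .
\end{equation}
Write $P\psi=F_1+F_2-h^{ab}\p_a\p_b\psi$. Since $|\mathcal M\psi|\lesssim|\p\psi|+|\psi|/r$, the term $F_1$ is handled by Cauchy--Schwarz and Hardy's inequality. Cauchy--Schwarz also handles $F_2$, except near $r_p$ when $\mathcal M=\p_t$. There we move $\p_t$ onto $F_2$ and use the undifferentiated part of the $\cX$ norm. In the term with $h$, we integrate by parts once. By \eqref{E:H}, the result is $\lesssim\mathcal I[\psi]^2+\delta\|\psi\|_\cX^2+\delta\sigma^{-1}\mathcal F[\psi]$. This proves \eqref{E:SOURCE}.

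\step{Step 2: The degenerate energy}
For $Y=\p_t$ and $\sw=0$, we have
\[
-2\mathcal J^t=\sa\psi_t^2+D\psi_r^2+\se|\sn\psi|^2,\qquad\mathcal J^r=\sfb\psi_t^2+D\psi_t\psi_r .
\]
We integrate \eqref{E:DIV} over $\{r\ge r_1\}$. Since $|D|\lesssim\sigma$ on $[r_1,r_s]$, the terms without a good sign are $O(\sigma\cN)$. We also use Hardy's inequality $\int_{r\ge r_s}\psi^2\le4\int_{r\ge r_s}(r-r_s)^2\psi_r^2$, and the bound $\int_{r_1\le r\le r_s}\psi^2\lesssim\sigma\cN$ that follows from the trace inequality. The result is
\begin{equation}\label{E:DEG}
\cE:=\sup_t\int_{r\ge r_1}\big(r^2\psi_t^2+|D|\psi_r^2+|\sn\psi|^2+\psi^2\big)+\int_{r=r_1}\psi_t^2\lesssim\cD .
\end{equation}

\step{Step 3: The Morawetz identity}
We integrate \eqref{E:DIV} over the same region with the choice \eqref{E:MULT}. Every term of $\mathcal J^t$ has a factor controlled by $\cE$, so the integrals at $t=0$ and $t=T$ are $O(\sqrt{\cE\cN})$. By \eqref{E:FORM}, on $\{r=r_1\}$ we have
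\[
|\mathcal J^r|\lesssim\psi_t^2+\sigma^2\psi_r^2+\sigma|\sn\psi|^2+\sigma\psi^2+|\psi|\big(|\psi_t|+\sigma|\psi_r|\big),
\]
and the integral of the right side is $O(\cD')$. On $\{r_1\le r\le r_s\}$, we have $\cB[\psi]\ge-C\psi^2$, and the spacetime integral of $\psi^2$ over this layer is $O(\sigma\cN)$. Hence
\begin{equation}\label{E:BINT}
\int_{[0,T]\times\{r\ge r_s\}}\cB[\psi]\le C\cD' .
\end{equation}

\step{Step 4: The undifferentiated term}
Let $\chi(t)$ be a cutoff that is supported in $(0,T)$ and equals $1$ on $[1,T-1]$. We apply \eqref{E:FREQ} to the Fourier modes of $\chi\psi$ and use Plancherel's theorem. At each time, the integrals of $|\cB[\psi]|$ and $|\cB[\chi\psi]|$ are $O(\cE)$. Thus \eqref{E:BINT} bounds the contribution of the first term in \eqref{E:FREQ} by $C\cD'$. The second term contributes at most $C\vartheta\cN$.

The third term involves only frequencies $|\mu|+\ell\le\Lambda$. On $\{r\le\Lambda\}$, we can write
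\[
P(\chi\psi)=\chi F-\chi h^{ab}\p_a\p_b\psi+[P,\chi]\psi=g_0+\p_ag_1^a,
\]
where
\[
|g_0|+|g_1|\lesssim|F|+\delta\jb t^{-1}|\p\psi|+\big(|\chi'|+|\chi''|\big)|\psi| .
\]
The $H^{-1}$ norms therefore contribute at most $C_\vartheta\cD$. For the trace, we use
\[
\mu^2|y(r_s)|^2\le2\mu^2|y(r_1)|^2+2\Lambda^2\sigma\|y'\|_{L^2(r_1,r_s)}^2,
\]
together with
\[
\int_{r=r_1}|\p_t(\chi\psi)|^2\lesssim\cE+\sup_t\|\psi(t,r_1,\cdot)\|_{L^2(\mathbb S^2)}^2\lesssim\cE+\sqrt{\cE\cN}.
\]
The two unit time intervals on which $\chi\ne1$ are covered by \eqref{E:DEG}. Combining these bounds with \eqref{E:BPLUS} and \eqref{E:BINT}, we obtain
\begin{equation}\label{E:BPLUSINT}
\int_{[0,T]\times\{r\ge r_s\}}\cB^+[\psi]\le C\vartheta\cN+C_\vartheta\cD' .
\end{equation}

\step{Step 5: Conclusion}
The estimates \eqref{E:DEG} and \eqref{E:BPLUSINT} control the part of $\|\psi\|_\cX^2$ that comes from $\{r\ge r_3\}$. They also control $[P_h,\chi_*]\psi$ in $L^2L^2$. Applying Lemma~\ref{L:RED} to $\chi_*\psi$, we find that $\cN\le C\vartheta\cN+C_\vartheta\cD'$. We fix $\vartheta$ with $C\vartheta\le1/2$, which gives $\cN\lesssim\cD$. We then fix $\sigma$ so small that the term $\sigma\cN$ in $\cD$ can be absorbed.
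\end{proof}

\subsection{Commuted estimates}

\begin{lemma}[Commutation with $\Gamma$]\label{L:GAMMA}
Let $k\le40$, let $\psi$ be regular to order $k$, and put $F_\alpha:=\Gamma^\alpha P\psi+h^{ab}\p_a\p_b\Gamma^\alpha\psi$. If $\delta$ is sufficiently small, then
\[
\sum_{|\alpha|\le k}\|\Gamma^\alpha\psi\|_\cX\lesssim\sum_{|\alpha|\le k}\big(\mathcal I[\Gamma^\alpha\psi]+\|F_\alpha\|_\cY\big).
\]
\end{lemma}

\begin{proof}
We order the multi-indices first by $|\alpha|$ and then by the number $j$ of factors $\p_r$, and we argue by induction. Let $\mathcal R$ be the sum of $|\p\Gamma^{\tilde\alpha}\psi|$ over all strictly earlier $\tilde\alpha$. If $j=0$, then $P_h\Gamma^\alpha\psi=F_\alpha$, and Proposition~\ref{P:BASIC} applies.

If $j\ge1$, write $\Gamma^\alpha=\p_r\Gamma^{\alpha'}$. Differentiating \eqref{E:P} gives
\begin{align}
|\p\Gamma^\alpha\psi|+|\p^2\Gamma^{\alpha'}\psi|&\lesssim|\Gamma^{\alpha'}P\psi|+\mathcal R&&(r\ge r_3),\label{E:OUT}\\
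\big(P+j(r^{-2}D)'\p_r\big)\Gamma^\alpha\psi&=\Gamma^\alpha P\psi+O(\mathcal R)&&(r\le r_2).\label{E:IN}
\end{align}
For \eqref{E:OUT}, we solved the equation for $\p_r^2\Gamma^{\alpha'}\psi$, using that $r^{-2}D\gtrsim1$ on $\{r\ge r_3\}$. Since $\delta$ is small, we may replace $\Gamma^{\alpha'}P\psi$ by $F_{\alpha'}$ in \eqref{E:OUT}. This controls the differentiated part of $\|\Gamma^\alpha\psi\|_\cX$ on $\{r\ge r_3\}$. For the undifferentiated part, we use $|\Gamma^\alpha\psi|\le\mathcal R$ and, near $r_p$, the local Hardy inequality
\[
\int u^2\,dr\lesssim\int(r-r_p)^2(u_r^2+u^2)\,dr .
\]
Finally, we apply Lemma~\ref{L:RED} to $\chi_*\Gamma^\alpha\psi$ and use \eqref{E:IN}.
\end{proof}

\begin{proposition}[Slow growth of the commuted energies]\label{P:GROWTH}
Let $N\le40$, let $\psi$ be regular to order $N$, and put $F_I:=\hat Z^IP\psi+h^{ab}\p_a\p_bZ^I\psi$. Suppose that $\En_N(0)\le B$ and that, whenever $|I|\le k\le N$,
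\begin{equation}\label{E:FI}
\|F_I(t)\|\le\delta\jb t^{-1}\En_k(t)+\jb t^{-1+\eta}\big(\En_{k-1}(t)+B\big).
\end{equation}
If $\delta$ is sufficiently small, then $\En_N(t)\lesssim B\jb t^\nu$ on $[0,T]$.
\end{proposition}

\begin{proof}
For $2\le T'\le T$, let $\mathbb X_k(T')$ be the sum over $|I|\le k$ of the $\cX$ norms of $Z^I\psi$ on $[0,T']$. We apply Lemma~\ref{L:GAMMA} to each $S^m\psi$, at order $k-4m$. By \eqref{E:SCOMM}, the sources are $F_I+F_I'$, where
\[
|F_I'|+|\p_tF_I'|\lesssim r^{-1}[\psi]_{k-2}.
\]
Near $r_p$, the undifferentiated part of the $\cX$ norm of $\Gamma u$ controls $\p u$. Hence
\[
\|r^{-(1+\eta)/2}[\psi]_{k-2}\|_{L^2L^2}\lesssim\mathbb X_{k-1}.
\]
In the definition of $\cY$, we assign the part of $F_I'$ in $\{r\le T'\}$ to $F_2$ and the rest to $F_1$. This gives $\|F_I'\|_\cY\lesssim(T')^\eta\mathbb X_{k-1}$. Together with \eqref{E:FI}, it follows that
\[
\mathbb X_k\lesssim(T')^\eta(B+\mathbb X_{k-1})+\delta\mathbb X_k+\delta\int_0^{T'}\frac{\En_k}{\jb t}\,dt+\Big(\delta\int_0^{T'}\frac{\En_k^2}{\jb t}\,dt\Big)^{1/2}.
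\]
Let $\mathbb Y_k:=\sup_{T'}(T')^{-(k+1)\eta}\mathbb X_k(T')$ and $\mathbb Y_{-1}:=0$. Then $\mathbb Y_k\lesssim B+\mathbb Y_{k-1}+\delta^{1/2}\mathbb Y_k$. For small $\delta$, induction gives $\mathbb Y_N\lesssim B$. Since $(N+1)\eta\le\nu$, the proposition follows.
\end{proof}

\subsection{A stationary estimate}

Let $P^\flat:=r^{-2}(\p_rD\p_r+\se\slashed\Delta)$ be the part of $P$ that contains no time derivative.

\begin{lemma}[Weighted estimate at zero frequency]\label{L:STAT}
Let $\lambda\in\{0,\frac14\}$ and $k\le40$. If $u=u(x)$ is smooth on $\Sigma$ and vanishes for large $r$, then
\[
\sum_{|\alpha|\le k}\|r^{-1-\lambda}\nabla\Gamma^\alpha u\|\lesssim\sum_{|\alpha|\le k}\|r^{-\lambda}\Gamma^\alpha P^\flat u\| .
\]
\end{lemma}

\begin{proof}
We first take $k=0$ and estimate the left side on $\{r\ge r_3\}$. We may treat the radial part of $u$ and its complement separately. For radial $u$, we have $Du_r=\int_{r_s}^ry^2P^\flat u\,dy$, and the one-dimensional Hardy inequality gives the bound.

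Now let $u$ have zero spherical means. Put $b:=2+2\lambda$ and $\varpi:=(\Lambda+r)^{-b}$. Since $D(r_s)=0$,
\[
\int_{r\ge r_s}\Big\{\varpi\big(Du_r^2+\se|\sn u|^2\big)-\tfrac12(D\varpi')'u^2\Big\}=-\int_{r\ge r_s}\varpi r^2uP^\flat u .
\]
With $y:=r/(\Lambda+r)$, we have $y\le\se+O(1/\Lambda)$, and therefore
\[
\frac{(D\varpi')'}{2\varpi}=\frac{b(b+1)}2y^2-by+O\Big(\frac1\Lambda\Big)\le\frac{b(b-1)}2y+O\Big(\frac1\Lambda\Big)\le\frac{15}8\se+O\Big(\frac1\Lambda\Big).
\]
On the other hand, $\int_{\mathbb S^2}|\sn u|^2\ge2\int_{\mathbb S^2}u^2$. For a large fixed $\Lambda$, the left side of the identity thus controls $\int\varpi(Du_r^2+|\sn u|^2+u^2)$. Cauchy--Schwarz gives the bound on $\{r\ge r_3\}$.

Let $\bar u$ be the mean of $u$ over $\{r_3\le r\le r_2\}$. We apply Lemma~\ref{L:RED} with $h=0$ to the time-independent function $\chi_*(u-\bar u)$, divide by $T$, and let $T\to\infty$. With Poincar\'e's inequality, this completes the case $k=0$. The rotations commute with $P^\flat$. The factors of $\p_r$ are handled by the induction in Lemma~\ref{L:GAMMA}, using \eqref{E:OUT}, \eqref{E:IN}, and the same time-independent form of Lemma~\ref{L:RED}.
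\end{proof}

\section{Bootstrap assumptions}\label{S:BOOT}

Let $R\ge1$ and $0\le t_0\le R$, and let $\Theta=\Theta_{R,t_0}$ be the function in \eqref{E:THETA}. We consider a smooth solution
\[
\phi=\eps\Theta+\psi
\]
to \eqref{E:QUASI} whose data satisfy
\begin{equation}\label{E:PSIDATA}
\|\p\psi(0)\|_{\mathcal H}\le\eps R^{-3/2},\qquad\psi(0)/r\in L^2(\Sigma).
\end{equation}
Computing the higher time derivatives from \eqref{E:QUASI} and using Lemma~\ref{L:TAIL}, we find that $\En_{40}[\psi](0)\lesssim\eps$. The local energy estimates, with the weights $r^{|\alpha|}$, show that $\psi$ remains regular to order $40$ for as long as $\p\phi$ is small and $\p^2\phi$ is bounded.

We assume that the solution exists on $[0,\Tboot]\times\Sigma$ for some $\Tboot\ge2$, and that on this region,
\begin{equation}\label{E:BOOT}
[\psi]_1\le\eps^{3/4}\jb t^{-1},\qquad[\psi]_{20}\le\eps^{3/4}\jb t^{-1+\eta}.
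\end{equation}
For small $\eps$, the local theory and \eqref{E:SOB} show that these assumptions hold with $\Tboot=2$. Throughout the next section, $R$ is sufficiently large, and $\eps$ is sufficiently small depending on $R$.

\section{A priori estimates based on the bootstrap assumptions}\label{S:APRIORI}

\subsection{Energy estimates}

\begin{proposition}[Energy estimates]\label{P:ENERGY}
Under the assumptions of Section~\ref{S:BOOT},
\begin{gather}
\En_{40}[\psi]\lesssim\eps\jb t^\nu,\qquad[\psi]_{37}\lesssim\eps\jb t^\nu r^{-1},\label{E:ENERGY}\\
|\hat Z^IP\psi|\lesssim\eps\src+\jb t^\nu\tau^{-1}[\psi]_{|I|+1}\qquad(|I|\le39).\label{E:PPSI}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{E:BOOT} and \eqref{E:TAIL1}, the matrix $h=h(x,\p\phi)$ satisfies \eqref{E:H} with $\delta=C\eps^{3/4}$. We apply $\hat Z^I$ to \eqref{E:QUASI}, where $|I|\le k\le40$. In each nonlinear product, all factors other than the two of highest order are bounded, by \eqref{E:BOOT}. The only term with $k+2$ derivatives of $\psi$ is $h^{ab}\p_a\p_bZ^I\psi$, which is part of $F_I$. By \eqref{E:TAIL1}, the terms that are linear or quadratic in $\Theta$ alone are $O(\eps\src)$. Hence
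\[
|F_I|\lesssim\eps\src+\eps\tau^{-1}[\psi]_k+\sum_{\substack{i\le j\le k\\ i+j\le k+1}}[\psi]_i[\psi]_j .
\]
If $i\le1$, we use the first bound in \eqref{E:BOOT}. Otherwise $2\le i\le20$ and $j\le k-1$, and we use the second. In view of \eqref{E:SRC}, this verifies \eqref{E:FI} with $B=C\eps$. Proposition~\ref{P:GROWTH} and \eqref{E:SOB} now give \eqref{E:ENERGY}.

The same expansion gives $|\hat Z^IP\psi|\lesssim\eps\src+(\eps\tau^{-1}+[\psi]_{20})[\psi]_{|I|+1}$. By \eqref{E:BOOT} and \eqref{E:ENERGY}, we have $[\psi]_{20}\lesssim\jb t^\nu\tau^{-1}$, which proves \eqref{E:PPSI}.
\end{proof}

\subsection{Decay away from the sound cone}

\begin{proposition}[Pointwise estimates]\label{P:AWAY}
Under the assumptions of Section~\ref{S:BOOT},
\begin{gather}
[\psi]_{34}\lesssim\eps\jb t^{2\nu}r^{-1}\dist^{-1/2},\qquad|\p^2\psi|\lesssim\eps\jb t^{3\nu}r^{-1}\dist^{-3/2},\label{E:KSPOINT}\\
[\psi]_{29}\lesssim\eps r^{1/4}\jb t^{-5/4+3\nu}.\label{E:LOCAL}
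\end{gather}
\end{proposition}

\begin{proof}\leavevmode

\step{Proof of \eqref{E:KSPOINT}}
We use the argument of \cite{KS}. For any function $u$, put
\[
a_1:=tu_{tt}+ru_{tr},\qquad a_2:=tu_{tr}+ru_{rr},\qquad a_3:=u_{rr}-u_{tt}.
\]
Then $|a_1|+|a_2|\lesssim[u]_4$ and $|a_3|\lesssim|Pu|+r^{-1}[u]_1$. Moreover,
\[
(t^2-r^2)u_{tt}=ta_1-ra_2+r^2a_3,\qquad(t^2-r^2)u_{tr}=ta_2-ra_1-tra_3 .
\]
The second derivatives with an angular component are $O(r^{-1}[u]_1)$. Since $\dist$ is comparable to $r\jb q/\tau$, we conclude that $\dist|\p^2u|\lesssim[u]_4+r|Pu|$.

We take $u=Z^I\psi$. By \eqref{E:P} and \eqref{E:SCOMM}, $PZ^I\psi=\hat Z^IP\psi+O(r^{-1}[\psi]_{|I|+1})$. Thus \eqref{E:PPSI} gives
\begin{equation}\label{E:KS}
\dist\,|\p^2Z^I\psi|\lesssim\jb t^\nu[\psi]_{|I|+4}+\eps r\src\qquad(|I|\le36).
\end{equation}
The right side has $L^2$ norm $O(\eps\jb t^{2\nu})$. Integrating from $r=\infty$ shows that
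\[
\dist r^2\|u(r,\cdot)\|_{L^2(\mathbb S^2)}^2\lesssim\|u\|^2+\|\dist\,\p_ru\|^2 .
\]
We apply this to $u=\p Z^I\psi$ and use Sobolev embedding on $\mathbb S^2$. This gives the first bound in \eqref{E:KSPOINT}. Inserting it into \eqref{E:KS} gives the second.

\step{Proof of \eqref{E:LOCAL}}
We may assume that $t$ is large. We claim that for $\lambda\in\{0,\frac14\}$ and $k\le36$,
\begin{equation}\label{E:GAIN}
\|r^{-1-\lambda}[\psi]_k\|\lesssim\mathcal Q_k:=t^{-1+\nu}\|r^{-\lambda}[\psi]_{k+4}\|+\eps t^{-1-\lambda}.
\end{equation}
We argue by induction on $k$. The part of the norm from $\{r\ge t/4\}$ is clearly bounded by $\mathcal Q_k$. Let $|I|\le k$. The identity $t\p_t=S-r\p_r$, together with \eqref{E:HARDY} and \eqref{E:KS}, gives
\begin{equation}\label{E:TIMEDER}
\|r^{-1-\lambda}\p_tZ^I\psi\|+\|r^{-\lambda}\p\p_tZ^I\psi\|_{L^2(r\le t/2)}\lesssim\mathcal Q_k .
\end{equation}

It remains to bound the spatial derivatives. Write $Z^I\psi=\Gamma^\alpha\tilde\psi$, where $\tilde\psi=\p_t^iS^m\psi$ and $\Gamma^\alpha$ is spatial. Since $P-P^\flat=O(1)\p\p_t+O(r^{-2})\p_t$, the identity \eqref{E:SCOMM} shows that
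\[
|\Gamma^\alpha P^\flat\tilde\psi|\lesssim|\hat Z^IP\psi|+r^{-1}[\psi]_{k-1}+\sum_{|I'|\le k}\big(|\p\p_tZ^{I'}\psi|+r^{-1}|\p_tZ^{I'}\psi|\big).
\]
By \eqref{E:PPSI}, \eqref{E:SRC}, \eqref{E:TIMEDER}, and the induction hypothesis, we get $\|r^{-\lambda}\Gamma^\alpha P^\flat\tilde\psi\|_{L^2(r\le t/2)}\lesssim\mathcal Q_k$.

At fixed $t$, we apply Lemma~\ref{L:STAT} to $\chi(r/t)\tilde\psi$, where $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. The terms in which $P^\flat$ differentiates $\chi$ are bounded by
\[
t^{-1}\sum_{|I'|\le k}\big(|\p Z^{I'}\psi|+r^{-1}|Z^{I'}\psi|\big),
\]
and their weighted norm is $O(\mathcal Q_k)$ by \eqref{E:HARDY}. This proves \eqref{E:GAIN}.

With $\lambda=0$, we obtain $\|r^{-1}[\psi]_{36}\|\lesssim\eps t^{-1+2\nu}$. Interpolating with \eqref{E:ENERGY} gives $\|r^{-1/4}[\psi]_{36}\|\lesssim\eps t^{-1/4+2\nu}$. The case $\lambda=\frac14$ then gives $\|r^{-5/4}[\psi]_{32}\|\lesssim\eps t^{-5/4+3\nu}$, and \eqref{E:LOCAL} follows from \eqref{E:SOB}.
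\end{proof}

\subsection{The wave zone}

We define the wave zone and its boundary by
\[
\cW:=\{r\ge R^8,\ |q|\le r^{1/8},\ t\le\Tboot\},\qquad\p\cW:=\cW\cap\big(\{r=R^8\}\cup\{|q|=r^{1/8}\}\big).
\]
In $\cW$, the coordinates $t$ and $r$ are comparable. We set
\[
L:=\p_t+\p_r,\qquad w:=r\p_t\phi,\qquad W:=\p_tw .
\]
We write $u=\cO(r^{-a})$ if $|Z^Iu|\lesssim\eps r^{-a}$ in $\cW$ for all $|I|\le20$.

\begin{lemma}[A perturbed Burgers equation]\label{L:BURGERS}
Let $b_0:=\lim_{r\to\infty}\frac r2\bar G^{ab}\hat\omega_a\hat\omega_b$. Then
\begin{equation}\label{E:BURGERS}
\cL w=\cO(r^{-6/5}),\qquad\text{where}\quad\cL:=L-\frac{b_0+\kappa w}r\,\p_t .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:ENERGY}, \eqref{E:HARDY}, and Lemma~\ref{L:TAIL}, the following bounds hold in $\cW$:
\[
[\phi]_{37}\lesssim\eps r^{-1+\nu},\qquad|Z^I\phi|\lesssim\eps r^{-1/4}\quad(1\le|I|\le37),\qquad|Z^Iq|\lesssim r^{1/8}.
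\]
Since $rL=S-q\p_t$, the functions $rL\phi$, $(rL)^2\phi$, $\Omega\phi$, and $\slashed\Delta\phi$ are all $\cO(r^{-1/4})$. Therefore
\[
r\Box\phi=-2Lw+r^{-1}\big\{(rL)^2\phi+rL\phi+\slashed\Delta\phi\big\}=-2Lw+\cO(r^{-5/4}).
\]
Each $\p_a-\hat\omega_a\p_t$ is a combination of $L$ and $r^{-1}\Omega$ with coefficients that are smooth in $\omega$. Hence
\begin{equation}\label{E:GOOD}
\p_a\phi=\hat\omega_a\frac wr+\cO(r^{-5/4}),\qquad\p_a\p_b\phi=\hat\omega_a\hat\omega_b\frac Wr+\cO(r^{-15/8+\nu}).
\end{equation}
Using \eqref{E:KAPPA}, we deduce that
\[
r(P-\Box)\phi+rh^{ab}\p_a\p_b\phi=\frac{2(b_0+\kappa w)}rW+\cO(r^{-5/4+\nu}).
\]
The term $r^{-1}Q$ decays faster still. Multiplying \eqref{E:QUASI} by $r$ now gives \eqref{E:BURGERS}.
\end{proof}

We have $\cL r=1$, and $\cL t>0$ for large $R$. Thus every point of $\cW$ is joined to $\p\cW$ by a backward integral curve of $\cL$ inside $\cW$, and $r$ parametrizes this curve.

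\begin{lemma}[The outgoing wave is rarefactive]\label{L:SIGN}
In $\cW$, we have $W<-\eps r^{-1/6}$.
\end{lemma}

\begin{proof}\leavevmode

\step{The remainder is small on the boundary}
We claim that
\begin{equation}\label{E:BDRY}
r|\p_t^2\psi|\lesssim\eps r^{-3/16+3\nu}\qquad\text{on }\p\cW .
\end{equation}
Where $|q|=r^{1/8}$, this follows from \eqref{E:KSPOINT}.

Where $r=R^8$, we have $t\le2R^8$. On $[0,\min\{\Tboot,2R^8\}]$, we apply Proposition~\ref{P:GROWTH} to $\p_t\psi$, with $h=0$ and $N=3$. Write $P\psi=-\eps P\Theta+\mathfrak N$, where $\mathfrak N$ collects the nonlinear terms of \eqref{E:QUASI}. By \eqref{E:BOOT}, \eqref{E:ENERGY}, and \eqref{E:TAIL1},
\[
\sum_{|\alpha|\le4}\|\Gamma^\alpha\mathfrak N\|\lesssim\eps^{7/4}\jb t^{-1+\eta+\nu}.
\]
By \eqref{E:TAIL3}, we have $\|\Gamma^\alpha\p_tP\Theta\|\lesssim R^{-7/4}\jb t^{-1}$. Solving the equation for the higher time derivatives at $t=0$ gives
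\[
\En_3[\p_t\psi](0)\lesssim\|\p\psi(0)\|_{\mathcal H}+\sum_{|\alpha|\le3}\|\Gamma^\alpha P\psi(0)\|\lesssim\eps R^{-3/2}+\eps R^{-7/4}+\eps^{7/4}.
\]
For $\eps$ small depending on $R$, we may therefore take $B=C\eps R^{-3/2}$. By \eqref{E:SOB}, we obtain $r|\p_t^2\psi|\lesssim\eps R^{-3/2+8\nu}$, which implies \eqref{E:BDRY} at $r=R^8$.

\step{The sign on the boundary}
By the definition of $\Theta$,
\[
W=-\eps\Psi'(q)+\eps\Psi'(t+r)+\eps r\zeta\p_t^3\Theta_0+r\p_t^2\psi .
\]
In $\cW$, we have $t_0\le R\le r^{1/8}$ and $|q|\le r^{1/8}$. Hence $\Psi'(q)\gtrsim r^{-5/32}$. The next two terms are $O(\eps/r)$, by \eqref{E:FLAT}. Since
\[
\frac5{32}<\frac16<\frac3{16}-3\nu
\]
and the implicit constants do not depend on $R$, the lemma holds on $\p\cW$ once $R$ is large.

\step{Propagation of the sign}
Differentiating \eqref{E:BURGERS} gives the Riccati equation
\[
\cL W=\frac\kappa rW^2+O(\eps r^{-6/5}).
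\]
Suppose that $W+\eps r^{-1/6}$ has a first zero along an integral curve of $\cL$ that starts on $\p\cW$. At this zero, for large $R$,
\[
\cL\big(W+\eps r^{-1/6}\big)\le\kappa\eps^2r^{-4/3}+C\eps r^{-6/5}-\tfrac16\eps r^{-7/6}<0 .
\]
This is impossible, because the function is negative before the zero.
\end{proof}

\subsection{Improvement of the bootstrap assumptions}

\begin{proposition}[Sharp pointwise estimates]\label{P:IMPROVE}
Under the assumptions of Section~\ref{S:BOOT},
\begin{equation}\label{E:IMPROVE}
[\psi]_1\le C_R\,\eps\jb t^{-1},\qquad[\psi]_{20}\le C_R\,\eps\jb t^{-1+\eta}.
\end{equation}
\end{proposition}

\begin{proof}\leavevmode

\step{Outside the wave zone}
For $t\le2R^8$, we use \eqref{E:ENERGY}. Let $t\ge2R^8$. If $r\le t^{3/4}$, then \eqref{E:LOCAL} gives $[\psi]_{20}\lesssim\eps t^{-17/16+3\nu}$. If $t^{3/4}\le r\le t/2$, then \eqref{E:KSPOINT} gives $[\psi]_{20}\lesssim\eps t^{-9/8+2\nu}$. At the remaining points outside $\cW$, we have $r\ge t/2$ and $\dist\ge r^{1/8}$, so \eqref{E:KSPOINT} gives $[\psi]_{20}\lesssim\eps t^{-17/16+2\nu}$. All three bounds are $O(\eps/t)$.

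\step{Low-order estimates in the wave zone}
Let $w_k:=\sum_{|I|\le k}|Z^Iw|$. By \eqref{E:KSPOINT} and \eqref{E:TAIL1}, we have $w_{20}\le C_R\eps$ on $\p\cW$. Integrating \eqref{E:BURGERS} gives $|w|\le C_R\eps$ in $\cW$. Each $\Gamma$ commutes with $L$, and therefore
\[
\cL\Gamma w=\frac\kappa rW\,\Gamma w+O(\eps r^{-6/5}).
\]
By Lemma~\ref{L:SIGN}, the coefficient $\kappa W/r$ is negative. It follows that $w_1\le C_R\eps$ in $\cW$.

\step{Higher-order estimates in the wave zone}
Let $2\le k\le20$ and $|I|\le k$. We apply $\Gamma^\alpha(S+1)^m$ to \eqref{E:BURGERS} and use $LS=(S+1)L$. The term with $b_0$ produces a commutator of size $O(r^{-1}w_{k-1}+r^{-2}w_k)$, and $r^{-2}w_k\lesssim\eps r^{-2+\nu}$. The quadratic term produces products $r^{-1}w_iw_j$ with $i,j\le k$ and $i+j\le k+1$. Hence
\[
|\cL Z^Iw|\lesssim r^{-1}\big\{w_1w_k+w_{k-1}+w_{k-1}^2\big\}+\eps r^{-6/5}.
\]
Put $\eta_k:=3^{k-20}\eta$. If $w_{k-1}\le C_R\eps r^{\eta_{k-1}}$ and $\eps$ is small, then Gr\"onwall's inequality along the integral curves gives $w_k\le C_R\eps r^{\eta_k}$. By induction, $w_{20}\le C_R\eps r^\eta$.

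Finally, \eqref{E:GOOD} and \eqref{E:TAIL1} give $[\psi]_k\lesssim r^{-1}(w_k+\eps)$ in $\cW$ for $k\le20$. This proves \eqref{E:IMPROVE}.
\end{proof}

\begin{proposition}[Global potential flows]\label{P:POTENTIAL}
There is an $R_*$ with the following property. Let $R\ge R_*$, let $0\le t_0\le R$, and let $\eps>0$ be sufficiently small depending on $R$. Then all smooth data satisfying \eqref{E:PSIDATA} launch a smooth solution to \eqref{E:QUASI} on $[0,\infty)\times\Sigma$. The estimates \eqref{E:LOCAL} and \eqref{E:IMPROVE} hold for all time.
\end{proposition}

\begin{proof}
Take $\eps$ so small that $C_R\eps\le\frac12\eps^{3/4}$. Then \eqref{E:IMPROVE} strictly improves \eqref{E:BOOT}, and it bounds $\p\phi$ and $\p^2\phi$. By the continuation criterion and continuity in time, the set of admissible $\Tboot$ is open and closed in $[2,\infty)$.
\end{proof}

\section{The global stability theorem}

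\subsection{Statement of the theorem}

Initial data for \eqref{E:EULER} consist of the four components of $\beta$ on $\{0\}\times\Sigma$. We call a one-form $\chi=\chi_0\,dt+\chi_i\,dx^i$ \emph{irrotational} on a set if $\p_i\chi_j=\p_j\chi_i$ there for $i,j=1,2,3$.

\begin{theorem}[Global existence and convergence to steady accretion]\label{T:GLOBAL}
Let $\bar\beta$ be the Bondi flow for some $1\le\gamma<5/3$ or the Michel flow for some $0<K<1$. Let $r_v>r_0$, and let $\mathfrak T_R$ be the tail \eqref{E:TAILDATA}. There is an $R_0$ such that for each $R\ge R_0$, there is an $\eps_0>0$ with the following property.

Let $0<\eps\le\eps_0$. Let $\chi$ be smooth, irrotational on $\{r\ge r_v\}$, and such that
\begin{equation}\label{E:MAINDATA}
\|\chi\|_{\mathcal H}\le\eps R^{-2}.
\end{equation}
Then the following conclusions hold for the data $\beta|_{t=0}=\bar\beta+\eps\mathfrak T_R+\chi$.
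\begin{enumerate}
\item (\textbf{Global existence}). The data launch a unique smooth solution to \eqref{E:NEWTON}, respectively \eqref{E:REL}, on $[0,\infty)\times\Sigma$.
\item (\textbf{Absorption of the vorticity}). There is a time $t_0$, depending only on $\bar\beta$, $r_0$, and $r_v$, such that $d\beta=0$ for $t\ge t_0$.
\item (\textbf{Convergence}). With a constant $C_R$ that may also depend on $r_v$,
\[
|\beta-\bar\beta|+|\p(\beta-\bar\beta)|\le\frac{C_R\,\eps}{1+t},\qquad|\beta-\bar\beta|\le\frac{C_R\,\eps\,r^{1/4}}{(1+t)^{6/5}}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Two consequences]
The accretion rate through any fixed sphere converges to its steady value at the rate $t^{-6/5}$. Also, $\chi$ is subject to no sign condition. Thus \emph{every} sufficiently small $\chi$ that is irrotational on $\{r\ge r_v\}$ leads to a global smooth solution after we add the tail of amplitude $\eps=R^2\|\chi\|_{\mathcal H}$.
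\end{remark}

\subsection{Proof of Theorem~\ref{T:GLOBAL}}

We reduce the theorem to Proposition~\ref{P:POTENTIAL} by a nonlinear version of Moncrief's observation on the vorticity \cite{Moncrief}. The steady radial velocity $\bar J^r/\bar J^0$ is negative. Let $2v_*>0$ be the minimum of its modulus on $[r_0,r_v+1]$, and set
\[
t_0:=1+\frac{r_v+1}{v_*}.
\]
We take $R\ge\max\{t_0,R_*\}$.

\step{The solution up to time $t_0$}
The form $\beta^{\mathrm{app}}:=\bar\beta+\eps\,d\Theta_{R,0}$ is closed, so it solves the second equation in \eqref{E:EULER}. By \eqref{E:TAIL3} and \eqref{E:FLAT}, it solves the first equation on $[0,t_0]$ up to an error of $\mathcal H$ norm $O(\eps R^{-7/4}+\eps^2)$.

The difference $\beta-\beta^{\mathrm{app}}$ therefore solves a symmetric hyperbolic system with data $\chi$ and a source of this size. The coefficients are bounded together with all their $r\nabla$ derivatives, uniformly in $R$. The energy flux through $\{r=r_0\}$ has a favorable sign. We commute with $r\nabla$ up to $40$ times and apply the standard energy estimate. For small $\eps$, the solution exists on $[0,t_0]$ and satisfies
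\begin{equation}\label{E:CAUCHY}
\sup_{t\le t_0}\|\beta-\beta^{\mathrm{app}}\|_{\mathcal H}\le C(t_0)\big(\eps R^{-2}+\eps R^{-7/4}+\eps^2\big)\le\eps R^{-3/2}.
\end{equation}
For the last inequality, we first take $R_0$ large and then take $\eps_0$ small.

\step{The vorticity leaves the domain}
By \eqref{E:EULER} and Cartan's formula, the Lie derivative of $d\beta$ along $J$ vanishes. At $t=0$ and $r\ge r_v$, the spatial components of $d\beta$ vanish by assumption, and the others vanish by \eqref{E:EULER}.

For small $\eps$, we have $J^r/J^0\le-v_*$ on $[0,t_0]\times\{r\le r_v+1\}$. Hence each fluid trajectory through a point of $[t_0-1,t_0]\times\Sigma$, followed backward, stays in $\Sigma$ and reaches $t=0$ in $\{r\ge r_v\}$. It follows that $d\beta=0$ on $[t_0-1,t_0]\times\Sigma$.

\step{The solution after time $t_0$}
Since $\Sigma$ is simply connected, we can write $\beta-\beta^{\mathrm{app}}=d\psi$ on this slab. Because $\nabla\psi(t_0)\in L^2(\Sigma)$, we can choose the additive constant so that $\psi(t_0)/r\in L^2(\Sigma)$.

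We now move the origin of time to $t_0$. Then $\Theta_{R,0}$ becomes $\Theta_{R,t_0}$, and \eqref{E:CAUCHY} becomes \eqref{E:PSIDATA}. Proposition~\ref{P:POTENTIAL} and Lemma~\ref{L:QUASI} extend $\beta$ to a global smooth solution with $d\beta=0$. The convergence estimates follow from \eqref{E:IMPROVE}, \eqref{E:LOCAL}, and Lemma~\ref{L:TAIL}, together with \eqref{E:CAUCHY} on the initial interval. Uniqueness is part of the local theory. \qed

\section{Breakdown for small localized data}

In this section, we show that the steady flows are not stable, in the class of smooth solutions, under all small perturbations.

\begin{theorem}[Finite classical lifespan]\label{T:BREAKDOWN}
Let $\bar\beta$ be as in Theorem~\ref{T:GLOBAL}. There is a $C>0$, and there are smooth radial perturbations $\chi_\eps$ for all small $\eps>0$, with the following properties. The $\chi_\eps$ are supported in a fixed compact set and are $O(\eps)$ in every $C^k$ norm. No radial $C^1$ solution with data $\bar\beta+\chi_\eps$ exists on $[0,e^{C/\eps}]\times\Sigma$.
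\end{theorem}

By uniqueness, the local solution with these data is radial for as long as it exists. The proof is a version of the classical argument of crossing characteristics; compare \cite{John}.

\begin{proof}\leavevmode

\step{Riemann invariants}
For radial flows, \eqref{E:EULER} forces $d\beta=0$. Equation \eqref{E:QUASI} then becomes a strictly hyperbolic $2\times2$ system for $(\phi_t,\phi_r)$ whose coefficients are smooth in $(1/r,\phi_t,\phi_r)$. For large $r$ and small $\p\phi$, it has Riemann invariants
\[
y_\pm=\phi_t\mp\phi_r+O\big(|\p\phi|/r+|\p\phi|^2\big)
\]
that are smooth in the same variables. Comparing with the flat wave equation and using \eqref{E:KAPPA}, we find that
\begin{gather}
(\p_t+\lambda_\pm\p_r)y_\pm=\frac{y_--y_+}r+O\Big(\frac{|y|}{r^2}+\frac{|y|^2}r\Big),\label{E:RI}\\
\lambda_+=\bar\lambda_+(r)+\frac\kappa2y_++O\Big(|y_-|+\frac{|y|}r+|y|^2\Big),\label{E:SPEED}
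\end{gather}
where $\bar\lambda_+=1+O(1/r)$ and $\lambda_-=-1+O(1/r+|y|)$.

\step{The data}
Fix a large $R$ and put $u:=t-\int_R^rdr/\bar\lambda_+$. Choose $\varphi\in C_c^\infty((0,1))$ with $0\le\varphi\le1$ and $\varphi(1/2)=1$. For $\eps\le1/R$, we define $\chi_\eps$ by
\[
y_-=0,\qquad ry_+=\eps R\,\varphi(u)\qquad\text{at }t=0 .
\]
Suppose that a $C^1$ solution exists on $[0,T]$. It equals the steady flow in $\{u\le0\}$, so $\{u=0\}$ is an outgoing characteristic. Let $\mathcal C$ be the outgoing characteristic that starts at $u=1/2$. By uniqueness for ordinary differential equations, $u>0$ along $\mathcal C$. Let $\mathcal S$ be the strip between the two curves.

\step{The characteristics must cross}
We make the bootstrap assumptions $u\le1$ and $|y|\le2\eps R/r$ in $\mathcal S$. A backward ingoing characteristic from a point of $\mathcal S$ stays in $\mathcal S$ until it reaches $\{u=0\}$ or $\{t=0\}$, and this takes time $O(1)$. Thus \eqref{E:RI} gives $|y_-|\lesssim\eps R/r^2$, and then
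\[
|(\p_t+\lambda_+\p_r)(ry_+)|\lesssim\eps R/r^2 .
\]
Consequently, $ry_+$ changes by $O(\eps)$ along each outgoing characteristic. For large $R$, this improves the assumption on $y$. By \eqref{E:SPEED}, it also shows that along $\mathcal C$,
\[
\frac{du}{dt}=1-\frac{\lambda_+}{\bar\lambda_+}\le-\frac{\kappa\eps R}{4r}\le-\frac{\kappa\eps R}{4(R+2t)} .
\]
This improves the assumption on $u$. Both assumptions therefore hold on $[0,T]$, and integration gives
\[
0<\frac12-\frac{\kappa\eps R}8\log\Big(1+\frac{2T}R\Big).
\]
Hence $T<\frac R2\exp\big(4/(\kappa\eps R)\big)$, which proves the theorem.
\end{proof}

\end{document}
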